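# Quantum cluster characters for quivers with potential

Claude

*Autonomous unpublished manuscript*

**Abstract.** Shen, Xiao and Xu attach to an acyclic quiver a character functor that is multiplicative up to a filtration. We split this filtration over the finite ground field, and we extend the split statement for cluster characters to quivers with potential. Taking traces of monodromy, we quantize the Caldero–Chapoton map on all objects of the cluster category of a Jacobi-finite quiver with potential. The result is an algebra homomorphism from a Hall algebra of two-term complexes to the quantum upper cluster algebra. For every injective-reachable quiver with a nondegenerate potential it is surjective, and its generic values form a bar-invariant, mutation-invariant basis that quantizes the generic basis.

## 1. Introduction

### 1.1. Previous results

The classical Caldero–Chapoton map is defined on all objects of the cluster category of a Jacobi-finite quiver with potential [DWZ2, Pa]. For injective-reachable quivers (those with a green-to-red sequence) with full-rank coefficients, its generic values form a basis of the upper cluster algebra [Pl, Q2]. The best quantum results known to us are the following.

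* **Acyclic quivers.** Rupel [Ru] and Qin [Q1] quantized the map. It is a homomorphism from a Hall algebra [BR]. There are multiplication formulas [CDZ], quantum generic bases [KQ], and Hall algebra realizations of the quantum cluster algebra [DXZ, FZ]. Shen, Xiao and Xu lifted the character to a functor $\mathcal Y_{\mathbf i}$ on mixed complexes over $\mathbb F_q$. Their main theorem [SXX, Theorem A] gives a filtration of $\mathcal Y_{\mathbf i}(F\star G)$ with associated graded object $\mathcal Y_{\mathbf i}(F)\odot\mathcal Y_{\mathbf i}(G)$. They obtain a splitting only over $\overline{\mathbb F}_q$. See [BH] for related Mackey filtrations.
* **General quivers.** Efimov [Ef] and Davison [Da] express quantum cluster *monomials* by vanishing cycles, building on [KS, Na]; see also [Fe]. Davison and Mandel [DMa] construct quantum theta bases from scattering diagrams. For arbitrary objects, [CXX, XXY] prove multiplication formulas for *weighted* characters, whose weights depend on the extension under consideration.

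We replace the filtration of [SXX] by an isomorphism and remove the acyclicity hypothesis. This gives a single quantum character defined on all objects.

### 1.2. The character functor

We work in one of two settings.

* **(F)** $\Bbbk=\mathbb F_q$, with mixed $\overline{\mathbb Q}_\ell$-complexes.
* **(H)** $\Bbbk=\mathbb C$, with complexes of monodromic mixed Hodge modules.

Write $\mathbf 1$ for the constant sheaf and $\mathbb L=\mathbf 1[-2](-1)$.

Let $Q$ be a finite quiver with vertices $1,\dots,n$ and Euler form $\langle d,e\rangle=\sum_i d_ie_i-\sum_{i\to j}d_ie_j$. Let $\operatorname{Rep}_e$ be its representation space, $G_e=\prod \mathrm{GL}(e_i)$, $R_e=\Bbbk[\operatorname{Rep}_e]^{G_e}$, and $\mathcal M_e=\operatorname{Spec}R_e$. The fibre of $\operatorname{Rep}_e$ over $0\in\mathcal M_e$ consists of the nilpotent representations.

Let $W$ be a potential, that is, a formal combination of cycles of length at least $2$. Let $J$ be its completed Jacobian algebra, with arrow ideal $\mathfrak m$. In (F) we assume that $W$ is polynomial. In (H) we assume only that $W$ is *algebraic*: for every $e$, the series $\operatorname{tr}W\in\widehat R_e$ lies in the henselization of $R_e$ at $0$. Every Jacobi-finite potential on a quiver without loops is right equivalent to a polynomial one [DWZ1, Theorem 4.6, Proposition 4.10].

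Let $\Phi_e$ be the vanishing cycle complex of $\operatorname{tr}W$ on $[\operatorname{Rep}_e/G_e]$, restricted to nilpotent representations. It is supported on $J$-modules, and is normalized to be $\mathbf 1$ when $W=0$.

If $\dim J<\infty$, put $A=J$. Otherwise fix any $N\ge1$, put $A=J/\mathfrak m^N$, and consider only vectors $e$ with $|e|=\sum e_i\le N$. In both cases, $J$-modules of dimension $e$ are $A$-modules.

Let $P_i$ be the projective $A$-module with $\operatorname{Hom}(P_i,V)=V_i$. For $p=(p^1,p^0)\in\mathbb N^n\times\mathbb N^n$, put
$$P^j=\bigoplus_i P_i^{\,p^j_i},\qquad \delta=p^0-p^1,\qquad H_p=\operatorname{Hom}_A(P^1,P^0),\qquad \mathfrak P_p=[H_p/(\operatorname{Aut}P^1\times\operatorname{Aut}P^0)].$$
For a presentation $f\in H_p$, let $\operatorname{Gr}^e(f)$ be the variety of $e$-dimensional quotient modules of $\operatorname{coker}f$. These varieties form a proper family over $\mathfrak P_p$. Pull $\Phi_e$ back to this family and push it forward to $\mathfrak P_p$. The resulting complex $\mathcal K_{p,e}$ has stalks $R\Gamma(\operatorname{Gr}^e(f),\Phi_e)$.

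For a bounded mixed complex $F$ on $\mathfrak P_p$ (non-monodromic in (H)), define
$$\mathcal Y(F)_e=R\Gamma_c(\mathfrak P_p,F\otimes\mathcal K_{p,e}).$$
Short exact sequences $0\to f''\to f\to f'\to0$ of two-term complexes give a correspondence
$$\mathfrak P_{p'}\times\mathfrak P_{p''}\xleftarrow{\ \mathsf q\ }\mathfrak E\xrightarrow{\ \mathsf p\ }\mathfrak P_{p'+p''}.$$
As in [SXX], put $F\star G=\mathsf p_!\mathsf q^!(F\boxtimes G)$.

**Theorem A.**

(a) *Let $(Q,W)$ be as above, with loops and oriented cycles allowed. In both settings there is an isomorphism, natural in $F$ on $\mathfrak P_{p'}$ and $G$ on $\mathfrak P_{p''}$,*
$$\mathcal Y(F\star G)_e\;\cong\bigoplus_{e'+e''=e}\mathbb L^{\delta'\cdot e''-\langle e',e''\rangle}\,\mathcal Y(F)_{e'}\otimes\mathcal Y(G)_{e''}.$$

(b) *For acyclic $Q$ and every word $\mathbf i$, the functor of [SXX] satisfies $\mathcal Y_{\mathbf i}(F\star G)\cong\mathcal Y_{\mathbf i}(F)\odot\mathcal Y_{\mathbf i}(G)$, naturally and over $\mathbb F_q$.*

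Suppose that $Q$ is acyclic. On the locus of injective presentations, $\mathcal K_{p,e}$ is the pullback along $\operatorname{coker}$ of the Lusztig sheaf for the doubled word. Thus (a) extends the case of [SXX] that produces cluster characters.

### 1.3. Quantum cluster algebras

Now work in (H), with $Q$ without loops. A complex $H$ of monodromic mixed Hodge structures carries a monodromy operator $\mathsf T$. Define
$$\chi(H)=\sum_{i,j}(-1)^i\operatorname{tr}\bigl(\mathsf T\mid \operatorname{gr}^{\mathrm{wt}}_jH^i\bigr)\,v^j .$$
The operator $\mathsf T$ is rational and quasi-unipotent, so $\chi(H)\in\mathbb Z[v^{\pm1}]$. Monodromy and weights are compatible with tensor products. Hence $\chi$ is a ring homomorphism on the Grothendieck ring, with $\chi(\mathbb L)=v^2$. Inserting $\mathsf T$ is what gives the correct classical limit: the ordinary weight polynomial would give Behrend-weighted Euler characteristics.

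Let $\widetilde B=(b_{ij})$ be an integral $m\times n$ matrix with $b_{ij}=\#(i\to j)-\#(j\to i)$ for $i,j\le n$. Let $\Lambda$ be an integral skew form with $\widetilde B^{T}\Lambda=(I_n\,|\,0)$. The quantum torus $\mathcal T$ over $\mathbb Z[v^{\pm1}]$ has product $X^gX^h=v^{\Lambda(g,h)}X^{g+h}$. Let $\mathcal U\subset\mathcal T$ be the quantum upper cluster algebra, with frozen variables inverted [BZ].

For $g\in\mathbb Z^m$ put $\delta(g)=-(g_1,\dots,g_n)$. For a variety $T\to\mathfrak P_p$ with $\delta=\delta(g)$, define
$$c_e(T)=v^{\langle e,e\rangle-\delta\cdot e}\,\chi\bigl(R\Gamma_c(T,\mathcal K_{p,e})\bigr),\qquad X_{T,g}=\sum_e c_e(T)\,X^{g+\widetilde Be}.$$
For a single presentation $f$, this depends only on $\operatorname{coker}f$ and $g$. So for Jacobi-finite $W$ it is defined on objects of the cluster category.

The function $f\mapsto c_e(f)$ is constant on a dense open subset of $H_p$. By Gaussian elimination, a general $f$ is the sum of an isomorphism and a general presentation of type $([-\delta]_+,[\delta]_+)$. The generic value therefore depends only on $\delta$ and $e$. Let $\mathbb X_g$ be the series with these generic coefficients. It is defined also when $\dim J=\infty$, by taking $N\ge|e|$ for each coefficient. A rigid presentation has an open orbit, so its character is $\mathbb X_g$.

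For $\dim J<\infty$, define the motivic Hall algebra
$$\mathcal H=\bigoplus_{g\in\mathbb Z^m}\ \bigoplus_{p^0-p^1=\delta(g)}K_0(\mathrm{Var}/\mathfrak P_p)\otimes_{\mathbb Z[\mathbb L]}\mathbb Z[v^{\pm1}].$$
Its product is $[T',g']\,[T'',g'']=v^{\Lambda(g',g'')-2h}\,[T,g'+g'']$. Here $T$ is the vector bundle $\operatorname{Hom}(P'^1,P''^0)$ over $T'\times T''$, its rank is $h$, and it carries the family
$$f_x=\begin{pmatrix}f''&x\\0&f'\end{pmatrix}.$$

**Theorem B.** *Assume $\dim J<\infty$.*

(a) *For every presentation $f$, the value of $c_e(f)$ at $v=1$ is the Euler characteristic of $\operatorname{Gr}^e(f)$.*

(b) *The map $[T,g]\mapsto X_{T,g}$ is an algebra homomorphism $\mathcal H\to\mathcal T$. In particular, let $E=\operatorname{Hom}_{K^b}(f',f''[1])$, with its family of middle terms. Then*
$$X_{f',g'}\,X_{f'',g''}=v^{\Lambda(g',g'')-2\dim E}\,X_{E,\,g'+g''}.$$

(c) *The image of this homomorphism lies in $\mathcal U$.*

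Part (b) also holds in (F), with $\chi$ the Frobenius trace and $v=-q^{1/2}$. There $X_{E}=\sum_{x\in E(\mathbb F_q)}X_{f_x}$.

**Theorem C.** *Assume that $Q$ has no loops or $2$-cycles.*

(a) *Suppose that $(Q,W)$ can be mutated along a given sequence of vertices. Then every quantum cluster monomial of the resulting seed equals $\mathbb X_g$, where $g$ is its $g$-vector. Here $J$ may be infinite-dimensional.*

(b) *If $W$ is nondegenerate and Jacobi-finite, the $\mathbb X_g$ are bar-invariant. The set $\{\mathbb X_g\}\subset\mathcal U$ does not depend on the initial seed, and the labels $g$ transform by tropical mutation.*

(c) *If $Q$ is injective-reachable and $W$ is nondegenerate, then $\{\mathbb X_g\}_{g\in\mathbb Z^m}$ is a $\mathbb Z[v^{\pm1}]$-basis of $\mathcal U$. It contains all quantum cluster monomials and specializes to the generic basis at $v=1$. In particular, $\mathcal U$ is a quotient of $\mathcal H$.*

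For every mutation sequence there is a polynomial potential as in (a) [DWZ1, Proposition 7.3]. Every injective-reachable quiver has a polynomial potential as in (c); see §7. Part (a) is a variant of the formulas of [Ef, Da]. To our knowledge, Theorem A is new, and so are Theorems B, C(b) and C(c) in this generality.

We do not prove associativity coherence for the isomorphisms of Theorem A. Nor do we extend the closed formula for the boundary term [SXX, Theorem C] beyond acyclic quivers.

**Example.** Take the oriented triangle $1\to2\to3\to1$ with $W=cba$. Let $f'=(0\to P_1)$ and let $f''=(P_1\to P_3)$ present the simple module $S_3$. Then $E=0$, and the formula in Theorem B(b) forces $c_{(1,1,1)}(f'\oplus f'')=v$. The Grassmannian is a point, so the constant sheaf would give $v^{-1}$. The stalk of $\Phi$ at $P_1\oplus S_3$ is $\mathbb L$, which gives $v$.

## 2. Vanishing cycles

For a function $w$ on $Y$, we use a triangulated functor $\phi_w$ whose values are supported on $w^{-1}(0)$. It has the following properties, also equivariantly.

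* **(V1)** $\phi_0=\mathrm{id}$, and $\phi_w$ commutes with $\mathbb L$, with smooth pullback and with proper pushforward.
* **(V2)** If $Y$ is smooth, $\phi_w\mathbf 1$ is supported on the critical locus.
* **(V3)** $\phi_{w\boxplus w'}(F\boxtimes F')\cong\phi_wF\boxtimes\phi_{w'}F'$ on $w^{-1}(0)\times w'^{-1}(0)$.
* **(V4)** Let $Y=Y_0\times Y_+\times Y_-$, where $\mathbb G_m$ acts trivially on $Y_0$ and with weights $\pm1$ on the vector spaces $Y_\pm$. Let $i:Y_0\times Y_+\to Y$ be the inclusion and $q:Y_0\times Y_+\to Y_0$ the projection. If $w$ is invariant and $F$ is equivariant, then $q_!i^*\phi_wF\cong\phi_{w|Y_0}\,q_!i^*F$.

In (H), $\phi_w$ is the monodromic vanishing cycle functor, which also commutes with duality. See [KS, §7], [DMe, §2] and [Sa], and see [Des] for (V4) and for stacks.

In (F), let $\mathcal L_\psi$ be an Artin–Schreier sheaf. Take the nearby cycles at $t=0$ of $F\otimes\mathcal L_\psi(w/t)$ on $Y\times\mathbb G_m$, and restrict to $w^{-1}(0)$. Fix once and for all a lift of Frobenius to the Galois group of $\mathbb F_q((t))$. This makes the result a complex over $\mathbb F_q$, and it is mixed by [De, 6.1.13]. Property (V1) is standard. Properties (V2), (V3) and (V4) follow from [La, 1.3.1.2], [Il, 4.7] and [Ri, Theorem 3.3], respectively.

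We write $\phi_W$ for $\phi_{\operatorname{tr}W}$. If $W$ is algebraic, we tacitly replace $\mathcal M_e$ by an affine étale neighbourhood of $0$ on which $\operatorname{tr}W$ is defined and which has one point over $0$. All spaces over $\mathcal M_e$ are base changed accordingly. This does not change their fibres over $0$. An identity of such functions that holds formally holds after shrinking the neighbourhood.

We record two consequences. By (V2) and (V4), the vanishing cycles of $\sum_{i=1}^r z_iz_i^*$ are $\mathbb L^r$, supported at the origin.

Next, let $C^1=\bigoplus_{i\to j}\operatorname{Hom}(V'_i,V''_j)$ parametrize block triangular extensions of $V'$ by $V''$, and let $q$ forget the $C^1$-coordinate. Apply (V4) to the constant sheaf on the graph in $\operatorname{Rep}_e\times\mathcal M_e$, and then apply (V3). This gives the integral identity of [KS]:
$$q_!\Phi_{e'+e''}\cong\mathbb L^{\dim C^1}\,\Phi_{e'}\boxtimes\Phi_{e''}.\tag{1}$$

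## 3. Proof of Theorem A

The following lemma adapts Karpenko's argument for relative cellular spaces [Ka].

**Lemma 1.** *Let $G$ be a connected linear algebraic group and $\rho:T\to B$ a morphism of $G$-varieties. Let $T=T_1\sqcup\dots\sqcup T_s$ be a $G$-stable partition such that every $T_1\cup\dots\cup T_\lambda$ is closed. Suppose that $\rho|_{T_\lambda}$ factors equivariantly as $T_\lambda\to S_\lambda\xrightarrow{\pi_\lambda}B$. Suppose that the first map is an affine space bundle of rank $d_\lambda$, that $S_\lambda$ is smooth and equidimensional, and that $\pi_\lambda$ is proper. Then there is a canonical equivariant isomorphism over $\Bbbk$,*
$$\rho_!\mathbf 1\cong\bigoplus_\lambda\mathbb L^{d_\lambda}\pi_{\lambda!}\mathbf 1 .$$

*Proof.* Let $\Gamma_\lambda\subset T\times_BS_\lambda$ be the closure of the graph of $T_\lambda\to S_\lambda$. The projection $\Gamma_\lambda\to T$ is proper, lands in $T_1\cup\dots\cup T_\lambda$, and is an isomorphism over $T_\lambda$.

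Let $t:\Gamma_\lambda\to S_\lambda$ be the other projection. Since $S_\lambda$ is smooth, the fundamental class of $\Gamma_\lambda$ is a morphism $\mathbf 1\to t^!\mathbb L^{d_\lambda}$. Proper pullback followed by its adjoint gives
$$s_\lambda:\rho_!\mathbf 1_T\longrightarrow\pi_{\lambda!}t_!\mathbf 1_{\Gamma_\lambda}\longrightarrow\mathbb L^{d_\lambda}\pi_{\lambda!}\mathbf 1 .$$

Consider the triangle $\rho_!\mathbf 1_{T_s}\to\rho_!\mathbf 1_T\to\rho_!\mathbf 1_{T\setminus T_s}\to$. The composite of its first arrow with $s_s$ is the trace map of the affine space bundle $T_s\to S_s$, which is an isomorphism. Hence $s_s$ and restriction identify $\rho_!\mathbf 1_T$ with $\mathbb L^{d_s}\pi_{s!}\mathbf 1\oplus\rho_!\mathbf 1_{T\setminus T_s}$. For $\lambda<s$, the map $s_\lambda$ factors through the corresponding map for $T\setminus T_s$. By induction, $(s_\lambda)_\lambda$ is an isomorphism. ∎

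**Proof of (b).** Up to a power of $\mathbb L$, the restriction of a Lusztig sheaf is $\rho_!\mathbf 1_T$. Here $T$ parametrizes representations that preserve a fixed graded subspace, together with a stable flag. The base $B$ is a product of two representation spaces.

Lusztig stratifies $T$ by the types of the two induced flags [Lus, §§4.3–4.6]. Each stratum is a vector bundle over a product of two varieties of representations with stable flags, and these are smooth and proper over the representation spaces. By Lemma 1, the complex in [SXX, Proposition 3.1] is the direct sum of its layers over $\mathbb F_q$. The proof of [SXX, Theorem 3.6] applies to this complex an additive functor, natural in $F$ and $G$, and identifies the images of the layers. This proves (b). ∎

**Proof of (a).** Put $p=p'+p''$ and $\operatorname{Res}=\mathbb L^{-\dim\mathsf q}\,\mathsf q_!\mathsf p^*$, where $\dim\mathsf q$ is the relative dimension of the vector bundle stack $\mathsf q$. By the projection and Künneth formulas, it suffices to prove
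$$\operatorname{Res}\mathcal K_{p,e}\cong\bigoplus_{e'+e''=e}\mathbb L^{\delta'\cdot e''-\langle e',e''\rangle}\,\mathcal K_{p',e'}\boxtimes\mathcal K_{p'',e''}.\tag{2}$$

The stack $\mathfrak E$ is the quotient of the space of matrices $f_x$ by block triangular automorphisms. Hence, on $H_{p'}\times H_{p''}$, we have $\operatorname{Res}=\mathbb L^{-h}q_!i^*$. Here $i$ is the inclusion of the matrices $f_x$, and $q$ forgets the $h$-dimensional block $x$.

*Step 1: a smooth model.* Choose $\nu\ge|e|$ such that paths of length at most $\nu$ span $A$. Let $\widetilde P^1,\widetilde P^0$ be the projective modules of types $p^1,p^0$ over the path algebra $\Bbbk Q$. Let $\widetilde H_p$ be the space of maps $\widetilde P^1\to\widetilde P^0$ whose entries involve only paths of length at most $\nu$. There is a linear surjection $\operatorname{pr}:\widetilde H_p\to H_p$, equivariant for $G_p=G_{p^1}\times G_{p^0}$.

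Let $\mathcal N$ be the variety of $e$-dimensional quotients $a:\widetilde P^0\twoheadrightarrow V$. It is open in a vector bundle over $[\operatorname{Rep}_e/G_e]$, and it is projective over $\mathcal M_e$ [ER]. Put
$$Z_{p,e}=\{(f,a)\in\widetilde H_p\times\mathcal N: af=0\}.$$
The module $V$ is spanned by paths of length at most $|e|$ applied to its generators. So $f\mapsto af$ maps $\widetilde H_p$ onto $\operatorname{Hom}(\widetilde P^1,V)$. Therefore $Z_{p,e}$ is a vector bundle over $\mathcal N$, and it is smooth of dimension
$$\dim Z_{p,e}=\dim\widetilde H_p+\delta\cdot e-\langle e,e\rangle.\tag{3}$$

The map $\pi:Z_{p,e}\to\widetilde H_p\times\mathcal M_e$ is proper. By (V1), the restriction of $\phi_W\mathbf 1_{Z_{p,e}}$ over $0$ is the pullback of $\Phi_e$. By (V2), it is supported where $V$ is a $J$-module, that is, on the family of varieties $\operatorname{Gr}^e(\operatorname{pr}f)$. Thus
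$$\operatorname{pr}^*\mathcal K_{p,e}\cong(\phi_W\pi_!\mathbf 1)|_{\widetilde H_p\times0}.\tag{4}$$

*Step 2: splitting.* Let $T\subset Z_{p,e}$ be the locus where $f$ has the form $f_x$. Let $\tilde h$ be the dimension of the block $x$ in $\widetilde H_p$, and let
$$\rho:T\to B=\widetilde H_{p'}\times\widetilde H_{p''}\times\mathcal M_e$$
be the projection. Put $V''=a(\widetilde P''^0)$ and $V'=V/V''$. Stratify $T$ by $e''=\dim V''$, in order of increasing $|e''|$. The initial unions are closed by semicontinuity of rank.

The stratum maps to the smooth variety $S=Z_{p',e'}\times Z_{p'',e''}$. The direct sum map $\mathcal M_{e'}\times\mathcal M_{e''}\to\mathcal M_e$ is graded, and only $(0,0)$ lies over $0$, so it is finite. Thus $S$ is proper over $B$. The map from the stratum to $S$ is a map over $B$, because $V$ and $V'\oplus V''$ have the same invariants.

Locally on $S$, choose bases of $V'$ and $V''$. A point of the stratum is then given by three data:

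* the off-diagonal blocks $\xi\in C^1$ of $V$;
* the $V''$-components $\eta$ of the images of the generators of $\widetilde P'^0$, which form a space of dimension $p'^0\cdot e''$;
* the block $x$.

The remaining condition $af=0$ consists of $p'^1\cdot e''$ linear equations in $(\xi,\eta,x)$. They are independent already in $x$, by the surjectivity in Step 1. Changes of splitting, which form the group $C^0=\bigoplus_i\operatorname{Hom}(V'_i,V''_i)$, act by translations. The action is free, since an automorphism of $V$ fixing the generators is trivial. So the stratum is an affine space bundle over $S$ of rank
$$\dim C^1-\dim C^0+p'^0\cdot e''-p'^1\cdot e''+\tilde h=\tilde h+\delta'\cdot e''-\langle e',e''\rangle .$$
Lemma 1 now gives a $G_{p'}\times G_{p''}$-equivariant isomorphism
$$\mathbb L^{-\tilde h}q_!i^*\pi_!\mathbf 1=\mathbb L^{-\tilde h}\rho_!\mathbf 1\cong\bigoplus_{e'+e''=e}\mathbb L^{\delta'\cdot e''-\langle e',e''\rangle}(S\to B)_!\mathbf 1 .$$

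*Step 3: vanishing cycles.* Apply $\phi_W$ and restrict to $0\in\mathcal M_e$. On the left, use (4) and apply (V4) to the $\mathbb G_m$ that scales $\widetilde P''^1$ and $\widetilde P''^0$. This gives $\operatorname{pr}^*\operatorname{Res}\mathcal K_{p,e}$.

On the right, $\operatorname{tr}W$ pulls back to $\operatorname{tr}W\boxplus\operatorname{tr}W$ on $S$. So (V1), (V3) and (4) give the pullback of the right side of (2).

Finally, $[\widetilde H_{p'}/G_{p'}]\times[\widetilde H_{p''}/G_{p''}]\to\mathfrak P_{p'}\times\mathfrak P_{p''}$ is a composite of affine space bundles. Pullback along it is fully faithful, so the isomorphism descends. This proves (2). ∎

## 4. Proof of Theorem B

From now on we work in (H). Write $\varepsilon_i$ for the standard basis vectors, $y^e=X^{\widetilde Be}$ and $y_k=y^{\varepsilon_k}$. Compatibility of $\widetilde B$ and $\Lambda$ gives
$$y^eX^g=v^{-\delta(g)\cdot e}X^{g+\widetilde Be},\qquad y^{e'}y^{e''}=v^{\langle e'',e'\rangle-\langle e',e''\rangle}y^{e'+e''}.\tag{5}$$

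**(a)** The stalk of $\Phi_e$ at $V$ is the cohomology of a Milnor ball relative to the Milnor fibre of $\operatorname{tr}W$. A $J$-module is a critical point. At a critical point, isolated or not, the monodromy of the Milnor fibre has Lefschetz number $0$, by A'Campo's theorem [AC]. So $\mathsf T$ has alternating trace $1$ on every stalk over $\operatorname{Gr}^e(f)$.

Stratify $\operatorname{Gr}^e(f)$ so that the cohomology sheaves are local systems, and split these into generalized eigenspaces of $\mathsf T$. The Euler characteristic of a local system is its rank times that of the base. Hence the alternating trace of $\mathsf T$ on $R\Gamma(\operatorname{Gr}^e(f),\Phi_e)$ is the Euler characteristic of $\operatorname{Gr}^e(f)$.

**(b)** Apply $\chi R\Gamma_c(T'\times T'',-)$ to (2) and insert the normalizations. For the bundle $T$ defining the product, we get
$$v^{-2h}c_e(T)=\sum_{e'+e''=e}v^{\delta'\cdot e''-\delta''\cdot e'+\langle e'',e'\rangle-\langle e',e''\rangle}\,c_{e'}(T')\,c_{e''}(T'').$$
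By (5), the exponent equals $\Lambda(g'+\widetilde Be',g''+\widetilde Be'')-\Lambda(g',g'')$. This proves multiplicativity.

Now identify $E$ with a complement of the null-homotopic maps in $\operatorname{Hom}(P'^1,P''^0)$. A linear choice of homotopies shows that the family $f_x$ is isomorphic to the pullback of its restriction to $E$. This gives the formula in (b).

**(c)** By [BZ, Theorem 5.1], an element of $\mathcal T$ lies in $\mathcal U$ if it is a Laurent polynomial in each adjacent seed. So fix a vertex $k$. For a representation $V$, the arrows at $k$ give maps
$$V_{\rm in}=\bigoplus_{a:i\to k}V_i\xrightarrow{\ \alpha\ }V_k\xrightarrow{\ \beta\ }V_{\rm out}=\bigoplus_{b:k\to j}V_j .$$
Write $e_{\rm in}$ and $e_{\rm out}$ for the outer dimensions.

Let $\overline Q$ be obtained from $Q$ by deleting $k$ and adding an arrow $[ba]$ for each path $ba$ through $k$. Then $V$ gives a representation $\overline V$ of $\overline Q$, of dimension $\bar e$. The potential $W$ becomes a series $[W]$ on $\overline Q$, with $\operatorname{tr}W(V)=\operatorname{tr}[W](\overline V)$.

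The map $\mathcal M_e\to\overline{\mathcal M}=\mathcal M_{\bar e}(\overline Q)$ is finite, since it is graded and $V$ is nilpotent whenever $\overline V$ is. For $e_k\ge e_{\rm in}$ it is an isomorphism, by the fundamental theorems of invariant theory for $\mathrm{GL}(e_k)$. In particular, *$[W]$ is algebraic*.

Fix $\bar e$. We show that the part of $X_{T,g}$ with this $\bar e$ is Laurent in the adjacent seed. As in [DWZ2], we use Grassmannians at the vertex $k$, but we do so before taking vanishing cycles. Only finitely many $e_k$ occur, and we take $\nu$ large for all of them. After stratifying $T$, we may assume that its family lifts to $\widetilde H_p$. For a complex $F$ on $\widetilde H_p\times\overline{\mathcal M}$, put
$$I(F)=\chi R\Gamma_c\bigl(T,(\phi_{[W]}F)|_{T\times0}\bigr).$$
This is additive on triangles, and $I(\mathbb LF)=v^2I(F)$. By (V1) and (4), its value on the pushforward of $\mathbf 1_{Z_{p,e}}$ is $\chi R\Gamma_c(T,\mathcal K_{p,e})$.

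A point of $Z_{p,e}$ is a map $f$ together with a submodule $U$ of the $\mathbb CQ$-module $M=\operatorname{coker}f$, with quotient $V$. Once the $U_j$ with $j\ne k$ are fixed, $U_k$ may be any subspace with
$$\alpha(U_{\rm in})\subset U_k\subset\beta^{-1}(U_{\rm out}).$$
Let $D$ and $l$ be the codimensions in $M_k$ of the lower and the upper bound. The space $M_k/\beta^{-1}(U_{\rm out})$ embeds in $V_{\rm out}$. The space $M_k/\alpha(U_{\rm in})$ is the cokernel of a map $\mathbb C^{p^1_k}\to\mathbb C^{p^0_k}\oplus V_{\rm in}$. Therefore
$$l\le e_{\rm out},\qquad D\ge e_{\rm in}+\delta_k.\tag{6}$$

Let $\Sigma_{l,D}\subset Z_{p,(\bar e,l)}$ be the locus with invariants $(l,D)$. The locus with the same invariants in $Z_{p,(\bar e,l+i)}$ is a Grassmannian bundle over $\Sigma_{l,D}$, with fibre $\operatorname{Gr}(i,D-l)$. This projection commutes with the maps to $\widetilde H_p\times\overline{\mathcal M}$. Applying $I$, we obtain elements $s_{l,D}\in\mathbb Z[v^{\pm1}]$ such that, for all $j$,
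$$\chi R\Gamma_c(T,\mathcal K_{p,(\bar e,j)})=\sum_{l,D}s_{l,D}\binom{D-l}{j-l}_{v^2}.$$

Put $\gamma=g+\widetilde B(\bar e,l)$, so that $\gamma_k=-\delta_k+e_{\rm out}-e_{\rm in}$. Raising $e_k$ from $l$ to $l+i$ raises $\langle e,e\rangle-\delta\cdot e$ by $i^2+i(2l-e_{\rm in}-e_{\rm out}-\delta_k)$. Also $X^{\gamma+i\widetilde B\varepsilon_k}=v^{-i\gamma_k}y_k^iX^\gamma$. So, up to a factor in $\mathbb Z[v^{\pm1}]$, the pair $(l,D)$ contributes
$$\sum_i\binom{D-l}{i}_{v^2}v^{i^2+2i(l-e_{\rm out})}y_k^iX^\gamma=\prod_{t=l-e_{\rm out}+1}^{D-e_{\rm out}}(1+v^{2t-1}y_k)\;X^\gamma .\tag{7}$$

The monomial $y_k$ does not involve $X_k$. If $\gamma_k\ge0$, then (7) is polynomial in $X_k$, so it is Laurent in the adjacent seed.

Suppose that $s=-\gamma_k>0$. By (6), the product in (7) contains the factors with $1\le t\le s$. The new cluster variable is $X'_k=(1+vy_k)X^{\kappa}$, where $\kappa=-\varepsilon_k+\sum_j[-b_{jk}]_+\varepsilon_j$. Hence
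$$(X'_k)^s=\prod_{t=1}^s(1+v^{2t-1}y_k)\,X^{s\kappa}.$$
So (7) is $(X'_k)^s$ times a Laurent polynomial in the $X_j$ with $j\neq k$. ∎

## 5. Changing the potential

Mutation need not preserve polynomial potentials. This is why we allow algebraic ones.

**Lemma 2.** *Let $Q$ have no loops.*

(a) *A right equivalence between algebraic potentials preserves all coefficients $c_e(f)$. So does adding a trivial quiver with potential.*

(b) *The reduced part of an algebraic potential can be chosen algebraic.*

*Proof.* (a) Let $\vartheta$ be an automorphism of the completed path algebra that takes $W$ to $W'$, up to cyclic equivalence. Modules of covariants are finite over $R_e$. So the graded $R_e$-module generated by the matrix functions $V_\omega$, for paths $\omega$ of positive length, is generated by finitely many of them. For each arrow $a$ we can therefore write a finite sum
$$V_{\vartheta(a)}=\sum_\omega\hat c_{a,\omega}V_\omega,\qquad\hat c_{a,\omega}\in\widehat R_e .$$

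For indeterminates $c=(c_{a,\omega})$, the same formula defines an equivariant map $\theta_c$ of $\operatorname{Rep}_e$ to itself. It induces a map $\bar\theta_c$ of the affine quotient. Let $U$ be an affine étale neighbourhood of $0$ on which both traces are defined. Consider the following polynomial equations in $(u',c,u)$, with $u',u\in U$: the map $\bar\theta_c$ sends the image of $u'$ to the image of $u$, and $\operatorname{tr}W(u)=\operatorname{tr}W'(u')$.

With $u'$ the tautological point, $\hat c$ gives a solution over $\widehat R_e$. Artin approximation [Ar, Theorem 1.10] gives a solution over a finer étale neighbourhood, with the same value at $0$. We obtain an equivariant morphism $\theta$ between étale neighbourhoods of the nilpotent cone, with $\operatorname{tr}W\circ\theta=\operatorname{tr}W'$. On nilpotent representations it is pullback along $\vartheta$.

The derivative of $\theta$ at the origin is the linear part of $\vartheta$, which is invertible. The locus where $\theta$ is not étale is closed and $G_e$-stable, and the closure of every nilpotent orbit contains the origin. So $\theta$ is étale along the nilpotent cone, and (V1) identifies the two complexes $\Phi_e$.

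Adding a trivial summand adds to $\operatorname{tr}W$ a split quadratic form in $2r$ new variables, for some $r$. This multiplies $\Phi_e$ by $\mathbb L^r$ and lowers $\langle e,e\rangle$ by $2r$. So $c_e$ is unchanged.

(b) After a linear change of arrows, the quadratic part of $W$ is $\sum a_ib_i$, with distinct arrows $a_i,b_i$. The proof of [DWZ1, Theorem 4.6] gives an automorphism that fixes the other arrows and takes $W$ to $\sum a_ib_i+W_{\rm red}$. Consequently, as a formal function, $\operatorname{tr}W_{\rm red}$ is the critical value of $\operatorname{tr}W$ in the directions $a_i,b_i$.

Let $C$ be the zero scheme of the derivatives of $\operatorname{tr}W$ in these directions. It is affine and $G_e$-stable. The projection $C\to\operatorname{Rep}_e(Q_{\rm red})$ is étale at the origin, which is a fixed point. By Luna's fundamental lemma [Lu], $C/\!/G_e\to\mathcal M_e(Q_{\rm red})$ is étale at $0$. The invariant function $\operatorname{tr}W|_C$ thus gives an element of the henselization, and its Taylor series is $\operatorname{tr}W_{\rm red}$. ∎

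## 6. Mutation

Let $Q$ have no loops, and let $k$ lie on no $2$-cycle. The premutation $Q'$ is $\overline Q$ together with the vertex $k$ and the reversed arrows $a^*,b^*$. Its potential is $W'=[W]+\sum[ba]a^*b^*$, which is algebraic by §4. By Lemma 2, the mutation $\mu_k(Q,W)$ has an algebraic representative, and its generic characters can be computed from $(Q',W')$.

Primes now refer to $(Q',W')$ and to the mutated seed. A representation $V'$ of $Q'$ has maps
$$V_{\rm out}\xrightarrow{\beta^*}V'_k\xrightarrow{\alpha^*}V_{\rm in}\xrightarrow{\ \tau\ }V_{\rm out},\qquad\tau=([ba]).$$
In $J'$ we have
$$a^*b^*=-\partial_{[ba]}[W],\tag{8}$$
and the right side is a series of paths of positive length in $\overline Q$.

Define $\sigma:\mathbb Z^m\to\mathbb Z^m$ by $(\sigma g)_k=-g_k$ and $(\sigma g)_j=g_j+[b_{jk}]_+g_k$ for $j\ne k$. Given $e$, let $e'$ be obtained by replacing $e_k$ with $e_{\rm in}-e_k$. The mutation rules [BZ, §3] say that $\sigma\widetilde Be=\widetilde B'e'$, and that $X^g\mapsto X'^{\sigma g}$ is an isomorphism $\sigma:\mathcal T\to\mathcal T'$.

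We work in the completion of $\mathbb Q(v)\otimes\mathcal T'$ in the variables $y'_1,\dots,y'_n$. Put $y=y'_k$ and
$$\mathbb E(y)=\sum_{b\ge0}\frac{v^{b^2}\,y^b}{\prod_{i=0}^{b-1}(v^{2b}-v^{2i})}.$$
Comparing coefficients gives $\mathbb E(v^2y)=(1+vy)\mathbb E(y)$.

**Proposition 3.** *If $s=g_k\ge0$ and $g'=\sigma g$, then*
$$\mathbb E(y)\,\mathbb X'_{g'}=\sigma(\mathbb X_g)\,\mathbb E(y).\tag{9}$$

The proof combines mutation of presentations [DF, Pl] with wall-crossing in the style of [Na, Ef].

*Proof. Step 1: comparing modules.* Fix $e$ with $e_k\le e_{\rm in}$. Let $Y$ be the variety of pairs $(\overline V,K)$, where $\overline V\in\operatorname{Rep}_{\bar e}(\overline Q)$ and $K\subset V_{\rm in}$ has dimension $e'_k$. Let $Y_0\subset Y$ be the locus $\tau|_K=0$. Let $Y'$ be the vector bundle $\operatorname{Hom}(V_{\rm out},K)$ over $Y$. Then:

* $[Y_0/G_{\bar e}]$ is the stack of representations of $Q$ with $\alpha$ surjective, via $K=\ker\alpha$.
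* $[Y'/G_{\bar e}]$ is the stack of representations of $Q'$ with $\alpha^*$ injective, via $K=\operatorname{im}\alpha^*$.

Over a standard chart of the Grassmannian, $Y'=Y_0\times\mathbb A^r\times\mathbb A^r$ with $r=e'_ke_{\rm out}$. The last two coordinates are $\zeta=\tau|_K$ and $\zeta^*=\beta^*$. Writing $w=\operatorname{tr}[W]$, we have
$$\operatorname{tr}W'=w(y_0,\zeta)+\zeta\cdot\zeta^*,\qquad\operatorname{tr}W=w(y_0,0).$$
Locally $w(y_0,\zeta)-w(y_0,0)=\zeta\cdot w_1(y_0,\zeta)$ for some $w_1$. The substitution $\zeta^*\mapsto\zeta^*-w_1$ turns $\operatorname{tr}W'$ into $\operatorname{tr}W+\zeta\cdot\zeta^*$. The étale neighbourhoods needed here can be chosen to restrict to Zariski open subsets of the nilpotent locus of $Y_0$.

Projection to $Y$ therefore identifies the two critical loci over nilpotent $\overline V$. On these loci, $V$ and $V'$ are nilpotent, the latter by (8). So $J$-modules with $\alpha$ surjective correspond to $J'$-modules with $\alpha^*$ injective. Moreover,
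$$\Phi'_{e'}\cong\mathbb L^r\Phi_e\ \text{ Zariski locally on the critical locus in }Y_0,\qquad\langle e',e'\rangle_{Q'}=\langle e,e\rangle_Q-2r.\tag{10}$$
The second formula follows from $\dim Y'=\dim Y_0+2r$.

*Step 2: comparing presentations.* Put $P_{\rm in}=\bigoplus_{a:i\to k}P_i$. The arrows give maps $\iota:P_k\to P_{\rm in}$ over $J$ and $\iota':P_{\rm in}\to P_k$ over $J'$. They induce $\alpha$ and $\alpha^*$, respectively.

Since $\delta_k=-s$, we may compute $\mathbb X_g$ from presentations $\overline P{}^1\oplus P_k^s\to P^0$, where $\overline P{}^1$ and $P^0$ have no summand $P_k$. Let $u=(u_1,u_2):\overline P{}^1\oplus P_{\rm in}^s\to P^0$ be a matrix with entries in $\mathbb C\overline Q$. Define presentations over $J$ and over $J'$ by
$$f=(u_1,\ u_2\iota^{\oplus s}),\qquad f'=\begin{pmatrix}u_1&u_2\\0&-\iota'^{\oplus s}\end{pmatrix}:\ \overline P{}^1\oplus P_{\rm in}^s\to P^0\oplus P_k^s .$$
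Then $f'$ has $\delta'=\delta(g')$, and $\delta'\cdot e'=\delta\cdot e$.

Let $\mathfrak N$ be the stack of triples $(V',x,z)$, where $V'$ is a nilpotent representation of $Q'$, $x\in\bigoplus_i (V'_i)^{p^0_i}$ and $z\in(V'_k)^s$. We require that
$$xu_1=0,\qquad xu_2=\alpha^*z,$$
and that the subrepresentation generated by $x$ and $z$ contain $V'_j$ for all $j\ne k$. Let $\mathfrak N^+\subset\mathfrak N$ be the locus where $x$ and $z$ generate $V'$. Let $\mathfrak N^-\subset\mathfrak N$ be the locus where $\alpha^*$ is injective.

The $J'$-modules in $\mathfrak N^+$ form the Grassmannians of $f'$. We claim that those in $\mathfrak N^-$ of dimension $e'$ form $\operatorname{Gr}^e(f)$.

On $\mathfrak N^-$, the element $z$ is determined by $x$, and the equations read $xu_1=0$ and $xu_2\in K^s$. Under Step 1 these become $xf=0$. By (8) and $\alpha^*z=xu_2$, the generation condition says that $x$ generates $\overline V$ under $\overline Q$. Since $\alpha$ is surjective, this means that $x$ generates $V$. Conversely, every quotient of $P^0$ has $\alpha$ surjective. This proves the claim.

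*Step 3: wall-crossing.* Consider a stack $\mathfrak S=[S/G]$ carrying a family of nilpotent representations of $Q'$ of dimension $d$. Assume that $G$ is special, so that its torsors are Zariski locally trivial. Put
$$\int\mathfrak S=v^{\langle d,d\rangle}\,\frac{\chi R\Gamma_c(S,\Phi'_d)}{\chi R\Gamma_c(G,\mathbf 1)}\,y'^{\,d}.$$
This is independent of the presentation and additive over stratifications.

Let $\mathfrak S_1*\mathfrak S_2$ be the stack of extensions with quotient in $\mathfrak S_1$ and subrepresentation in $\mathfrak S_2$. Its fibres over $\mathfrak S_1\times\mathfrak S_2$ are $[C^1/C^0]$. So (1) and (5) give $\int(\mathfrak S_1*\mathfrak S_2)=\int\mathfrak S_1\cdot\int\mathfrak S_2$. The stack of all powers $S_k^b$ of the simple module at $k$ has integral $\mathbb E(y)$.

We stratify $\mathfrak N$ in two ways.

* The subrepresentation generated by $x,z$ lies in $\mathfrak N^+$, and the quotient is some $S_k^b$. Every such extension occurs.
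* The subspace $\ker\alpha^*$ is a subrepresentation $S_k^b$, and the quotient lies in $\mathfrak N^-$. Every such extension occurs, and the lifts of $z$ form an affine space $\mathbb A^{sb}$.

Therefore
$$\mathbb E(y)\int\mathfrak N^+=\int\mathfrak N=\Bigl(\int\mathfrak N^-\Bigr)\mathbb E(v^{2s}y).$$
Multiply on the right by $X'^{g'}$. By (5), $\mathbb E(v^{2s}y)X'^{g'}=X'^{g'}\mathbb E(y)$. By Step 2, (5) and (10),
$$\Bigl(\int\mathfrak N^+\Bigr)X'^{g'}=X'_{f',g'},\qquad\Bigl(\int\mathfrak N^-\Bigr)X'^{g'}=\sigma(X_{f,g}).$$
The local isomorphism in (10) suffices here, because $\operatorname{Gr}^e(f)$ lifts to $Y_0$ Zariski locally and $\chi$ is additive. We have proved (9) with $X_{f,g}$ and $X'_{f',g'}$ in place of the generic characters.

*Step 4: genericity.* Each coefficient of (9) involves finitely many $c_e$. So we may work modulo $\mathfrak m^N$, with $u$ in a sufficiently large finite-dimensional vector space. It suffices to find $u$ for which both $f$ and $f'$ lie in prescribed dense open sets that are stable under automorphisms.

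The map $u\mapsto f$ is a linear surjection, since every path from another vertex to $k$ ends with an arrow $a$. By (8), $u\mapsto f'$ maps onto the set of presentations with bottom row $(0,-\iota'^{\oplus s})$.

The bottom row of any presentation of this type maps into $\operatorname{rad}P_k^s$. Surjectivity onto the radical is a nonempty open condition. Two surjections from one projective module onto a given module differ by an automorphism of the source. Hence a general presentation is isomorphic to some $f'$.

Both requirements on $u$ are thus nonempty open conditions, and they can be met together. ∎

## 7. Proof of Theorem C

We first interpret (9). The ring homomorphism $z\mapsto\mathbb E(y)^{-1}\sigma(z)\mathbb E(y)$ sends $X_j$ to $X'_j$ for $j\ne k$. It sends $X_k$ to
$$(1+vy)X'^{\sigma\varepsilon_k}=X'^{-\varepsilon_k+\sum_j[b_{jk}]_+\varepsilon_j}+X'^{-\varepsilon_k+\sum_j[-b_{jk}]_+\varepsilon_j}.$$
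This is the quantum exchange relation. So if an element is Laurent in both seeds, its two expansions are related as in (9). In that relation, either series determines the other. We conclude:

> (∗) Suppose that an element is Laurent in both seeds. Its expansion in the first is $\mathbb X_g$ if and only if its expansion in the second is $\mathbb X'_{g'}$.

So far $g_k\ge0$. For $g_k<0$, exchange the roles of the two seeds. This is allowed by Lemma 2, because $\mu_k$ is an involution on reduced quivers with potential up to right equivalence [DWZ1, Theorem 5.7]. Thus (∗) holds for all $g$, where $g'$ is the tropical mutation
$$g'_k=-g_k,\qquad g'_j=g_j+[b_{jk}]_+[g_k]_+-[-b_{jk}]_+[-g_k]_+\quad(j\neq k).$$

**(a)** In its own seed, a cluster monomial is $X^g$ with $g_1,\dots,g_n\ge0$. Then $P^0=0$, so $\mathbb X_g=X^g$. The monomial is Laurent in every seed [BZ]. Apply (∗) backwards along the sequence. Since $c_0=1$, the resulting label is its $g$-vector.

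**(b)** Jacobi-finiteness is preserved by mutation [DWZ1, Corollary 6.6]. When $\dim J<\infty$, only finitely many $e$ occur, so $\mathbb X_g=X_{f,g}$ for general $f$. This element lies in $\mathcal U$ by Theorem B(c). Now (∗) gives independence of the seed.

For bar-invariance, Lemma 2 lets us assume that $W$ is polynomial. Since $\dim J<\infty$, the arrow ideal of the uncompleted Jacobian algebra satisfies $\mathfrak m^N=\mathfrak m^{2N}$ for large $N$. On the critical scheme of $\operatorname{tr}W$, the matrix entries of paths of length $N$ therefore generate an idempotent ideal. For $N\ge|e|$, this ideal cuts out the nilpotent locus. So that locus is open and closed in the critical locus.

It follows that the nilpotent part of $\phi_W\mathbf 1_{Z_{p,e}}$ is a direct summand, self-dual up to a power of $\mathbb L$. Its support is proper over $\widetilde H_p$. Put $d=\delta\cdot e-\langle e,e\rangle$ and $\mathcal K=\operatorname{pr}^*\mathcal K_{p,e}$. By (3) and (4),
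$$\mathbb D\mathcal K\cong\mathbb L^{-d-\dim\widetilde H_p}\,\mathcal K .$$
At a general point $f$ we have $i_f^!\mathcal K\cong\mathbb L^{\dim\widetilde H_p}\,i_f^*\mathcal K$. Hence $\mathbb D(\mathcal K_f)\cong\mathbb L^{-d}\mathcal K_f$.

Duality negates weights. The operators $\mathsf T$ and $\mathsf T^{-1}$ have equal traces, because these traces are real sums of roots of unity. So $c_e(f)=v^{-d}\chi(\mathcal K_f)$ is invariant under $v\mapsto v^{-1}$.

**(c)** Nondegenerate potentials exist over $\mathbb C$ [DWZ1, Corollary 7.4]. On an injective-reachable quiver they are Jacobi-finite (see [Q2, §1.2]), so they may be taken polynomial.

We use Qin's criterion [Q2, Theorem 4.3.1], which holds over $\mathbb Z[v^{\pm1}]$; see also [Q3, Theorem 2.11]. It states the following for an injective-reachable seed. Let $(z_g)_{g\in\mathbb Z^m}$ be elements of $\mathcal U$. Suppose that in every seed, $z_g$ has the form $X^{g'}+\sum_{0\ne e\in\mathbb N^n}c_eX^{g'+\widetilde B'e}$, where $g'$ is the tropical transform of $g$. Then $(z_g)$ is a basis of $\mathcal U$.

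By (b), the $\mathbb X_g$ satisfy this hypothesis. They include the cluster monomials by (a). By Theorem B(a), they specialize to the generic Caldero–Chapoton characters. Each is the character of a single presentation, so $\mathcal H\to\mathcal U$ is surjective. ∎
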